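# The Hitchin map on Morgan–Shalen compactifications in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daskalopoulos, Dostoglou and Wentworth proved that the Hitchin map of a Riemann surface extends continuously to the Morgan–Shalen compactification of the $SL_2(\mathbb C)$ character variety. We extend this to every connected complex reductive group and every compact Kähler manifold, and prove a version for all closed Riemannian manifolds. The compactification is defined by webs, or spin networks, which for $SL_2$ are just traces. For $SL_n$ with $n\ge3$, we show that the statement is false for the compactifications by traces or by length functions. As an application, we prove the geometric P=W conjecture for a class of parabolic character varieties of arbitrary rank and genus.

## 1. Introduction

### Previous results

The main theorem of [DDW] says that, on a closed Riemann surface of genus at least two, the Morgan–Shalen limit of a divergent sequence of $SL_2(\mathbb C)$-representations determines the limiting direction of its quadratic differentials. The resulting extension of the Hitchin map is continuous and surjective. The Fuchsian case is due to Wolf [W].

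He, Wentworth and Zhang [HWZ] proved the analogue for $SL_2(\mathbb C)$ on closed 3-manifolds. Huang and Su [HS] obtained a version for $GL_2(\mathbb C)$, and deduced the geometric P=W conjecture in rank two for closed surfaces.

In higher rank, Parreau [P1] constructed a compactification by Weyl chamber valued length functions. Katzarkov, Noll, Pandit and Simpson [KNPS] proposed relating the boundary of the character variety to the Hitchin base through harmonic maps to buildings. Asymptotics along *rays* of Higgs bundles were established by Mochizuki [Mo], Loftin–Tamburelli–Wolf [LTW] and Sagman–Smillie [SS], among others. To my knowledge, no analogue of [DDW] for arbitrary divergent sequences was known for a simple group of rank at least two.

### The compactification

Let $M$ be a closed connected Riemannian manifold of dimension $m$, and put $\Gamma=\pi_1M$. Let $G$ be a connected complex reductive group and $\mathcal X=\mathrm{Hom}(\Gamma,G)/\!/G$. We represent points of $\mathcal X$ by reductive representations.

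For a countable family $\mathcal F$ of regular functions on $\mathcal X$, put
$$L_f=\log(2+|f|),\qquad L=(L_f)_{f\in\mathcal F}.$$
Following Morgan and Shalen [MS], let $\overline{\mathcal X}$ be the closure of the image of $\rho\mapsto(\rho,[L(\rho)])$ in $\mathcal X^+\times\mathbb P([0,\infty)^{\mathcal F})$. Here $\mathcal X^+$ is the one-point compactification.

A *$\Gamma$-graph* is a finite directed graph in which each edge $e$, from $e^-$ to $e^+$, has a label $\gamma_e\in\Gamma$. We use the following families $\mathcal F$.

* **$G=SL_n(\mathbb C)$: webs** (cf. [Sik]). Take a connected $n$-valent $\Gamma$-graph in which every vertex is a source or a sink. Put the matrix $\rho(\gamma_e)$ on each edge. Contract the row indices at each source, and the column indices at each sink, with the alternating tensor. This gives a function on $\mathcal X$, up to sign.
* **Other semisimple $G$: spin networks.** Fix irreducible representations $\pi_k:G\to GL(V_k)$ whose highest weights $\omega_1,\dots,\omega_l$ are positive multiples of the fundamental weights. Colour each edge of a $\Gamma$-graph by an index $k(e)$ and put $\pi_{k(e)}(\rho(\gamma_e))$ on it. At each vertex, contract with a $G$-invariant tensor from a basis fixed once and for all.
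* **Other reductive $G$:** the family for the adjoint group $G^{\rm ad}$, together with the functions $\chi(\rho(\gamma))$, for $\gamma\in\Gamma$ and characters $\chi$ of $G$.

The space $\overline{\mathcal X}$ does not depend on the metric, and $\mathrm{Out}(\Gamma)$ acts on it. For $SL_2$, a web is an even cycle, with function $\pm\operatorname{tr}\rho(\gamma_1\gamma_2^{-1}\gamma_3\cdots\gamma_{2p}^{-1})$. So in that case $\overline{\mathcal X}$ is exactly the compactification used in [DDW].

### New results

Fix a maximal compact subgroup $K$, a $K$-invariant inner product on $\mathfrak p=i\mathfrak k$, and a closed Weyl chamber $\mathfrak a^+\subset\mathfrak a\subset\mathfrak p$. Put $Y=G/K$. Each tangent vector $\xi$ of $Y$ is $G$-equivalent to a unique $\xi^+\in\mathfrak a^+$.

Let $u_\rho:\widetilde M\to Y$ be a $\rho$-equivariant harmonic map. Define its *spectral form* and its size by
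$$\lambda_\rho:TM\to\mathfrak a^+,\quad\lambda_\rho(v)=(du_\rho(v))^+,\qquad R(\rho)=\|\lambda_\rho\|.$$
Here $\|\cdot\|$ is the $L^2$ norm for the Liouville probability measure on the unit tangent bundle $SM$. Thus $R^2$ is a constant multiple of the energy.

**Theorem A.**

1. If $r_i\to\infty$ and $L(\rho_i)/r_i\to\ell\in[0,\infty)^{\mathcal F}$ pointwise, then $\lambda_{\rho_i}/r_i$ converges in $L^2$ to a limit $\Lambda_\ell$ depending only on $\ell$. If $\ell\neq0$, then $\Lambda_\ell\ne0$.
2. The space $\overline{\mathcal X}$ is compact, and $\rho\mapsto\lambda_\rho/(1+R(\rho))$ extends continuously to it.
3. If $G$ is semisimple and $\ell'\le\ell$ are two limits as in (1), then
$$\|\Lambda_\ell-\Lambda_{\ell'}\|^2\le\|\Lambda_\ell\|^2-\|\Lambda_{\ell'}\|^2.$$

Suppose now that $M$ is Kähler. The $(1,0)$-part $\theta$ of $du_\rho$ is the Higgs field. Let $I_j$ be basic invariant polynomials on $\mathfrak g$, of degrees $n_j$. The Hitchin map is
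$$h:\mathcal X\to\mathcal A=\bigoplus_jH^0(M,\mathrm{Sym}^{n_j}\Omega^1_M),\qquad h(\rho)=(I_j(\theta))_j.$$
Let $\mathbb R_{>0}$ act on $\mathcal A$ with weights $n_j$, and put $S(\mathcal A)=(\mathcal A\setminus0)/\mathbb R_{>0}$. Then $\overline{\mathcal A}=\mathcal A\cup S(\mathcal A)$ is a closed ball, in which $a_i\to[a]$ means that $r_i^{-1}\cdot a_i\to a$ for some $r_i\to\infty$.

**Theorem B.** For every compact Kähler manifold and every connected complex reductive group, $h$ extends to a continuous map $\overline{\mathcal X}\to\overline{\mathcal A}$ taking the boundary into $S(\mathcal A)$. For Riemann surfaces of genus at least two, the extension is surjective.

For $SL_2$ on a surface, this is the continuity and surjectivity theorem of [DDW]. I do not generalise their additional deduction, from Skora's theorem, of injectivity on the closure of the discrete faithful representations.

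In higher rank, webs cannot be replaced by loops.

**Theorem C.** Let $M$ be any closed Riemann surface of genus at least two, and let $G=SL_n(\mathbb C)$ with $n\ge3$. There are two divergent paths in the Hitchin component with the following properties.

* They have the same limit in Parreau's compactification.
* They have the same limit in the Morgan–Shalen compactification defined by all the functions $\operatorname{tr}\wedge^k\rho(\gamma)$.
* Their images under $h$ converge to different points of $S(\mathcal A)$.

So $h$ extends continuously to neither of these compactifications.

Finally, let $\Sigma$ be a closed Riemann surface of genus $g$ with $k\ge1$ marked points. Let $\mathcal M_B$ be the $GL_n(\mathbb C)$ character variety of the punctured surface, with prescribed semisimple local monodromy classes. The classes are *generic* if the product of all their eigenvalues is $1$, and no product of $n'$ eigenvalues from each class is $1$ when $0<n'<n$.

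**Theorem D.** Suppose the classes are generic, regular and of finite order, and that $n\geq2$ and $n(2g-2)+(n-1)k\ge2g$. Then the geometric P=W conjecture of [KNPS] holds for $\mathcal M_B$.

The last inequality is automatic for $g\ge2$. The conjecture is recalled in §7. Su [Su] proved that the dual boundary complex of these varieties is a homotopy sphere. What is new is the comparison with the Hitchin map. Earlier cases of that comparison include ranks one and two, elliptic curves, and some low-dimensional moduli spaces; see [HS, §1].

The proof of Theorem A uses no trees or buildings. By the Kempf–Ness method, $L(\rho)$ determines, up to bounded error, how short the edges of an equivariant finite network in $Y$ can be made. We use this to transfer a discretised harmonic map from one representation to another. Convexity of the energy then compares the spectral forms.

## 2. Standard facts

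**(H1)** A representation has an equivariant harmonic map if and only if it is reductive. The map is unique up to the centraliser, and it minimises energy among equivariant Lipschitz maps [C]. In particular, $\lambda_\rho$ is well defined.

**(H2)** The Bochner formula [ES] for $u=u_\rho$ gives
$$\tfrac12\Delta|du|^2\ge|\nabla du|^2+\sum_{i,j}|[du(e_i),du(e_j)]|^2-C|du|^2.$$
Integration and the mean value inequality give, uniformly in $\rho$,
$$\sup|du|+\|\nabla du\|_{L^2}+\|[du,du]\|_{L^2}\le CR(\rho).\tag{1}$$

**(H3)** Suppose $R(\rho_i)$ is bounded. By (1) and elliptic regularity, after conjugation a subsequence of the $u_{\rho_i}$ converges locally smoothly. The representations converge along a further subsequence, and their limit is reductive by (H1). So the sublevel sets of $R$ are compact, and $\rho\mapsto\lambda_\rho$ is continuous on each of them.

Until further notice, $G$ is semisimple. For $SL_n$ we take $V_k=\wedge^k\mathbb C^n$ with $1\le k<n$. Give each $V_k$ a $K$-invariant Hermitian norm. Define $\vec d(gK,g'K)\in\mathfrak a^+$ by $g^{-1}g'\in K\exp(\vec d\,)K$. Then $d=|\vec d|$ is the distance on $Y$, and
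$$d_k(gK,g'K):=\omega_k\big(\vec d(gK,g'K)\big)=\log\|\pi_k(g^{-1}g')\|_{\rm op}.$$
So $d_k$ satisfies the triangle inequality, and $0\le d_k\le Cd$.

The function $d_k$ is convex along geodesics of $Y\times Y$. Indeed, put $p(gK)=\pi_k(g)\pi_k(g)^*$. Then $e^{2d_k(y,y')}$ is the least $c$ with $p(y')\le c\,p(y)$. The map $p$ takes geodesics to weighted geometric means $p_0\#_sp_1$. These means are monotone in both arguments [KA], and $(c_0p_0)\#_s(c_1p_1)=c_0^{1-s}c_1^s(p_0\#_sp_1)$. Convexity follows.

For $a,b\in\mathfrak a^+$ and $\eta\ge0$, we have
$$\omega_k(a)\le\omega_k(b)+\eta\ \text{ for all }k\quad\Longrightarrow\quad|a|\le|b|+C\eta.\tag{2}$$
To see this, write $\langle a,\cdot\rangle=\sum c_k\omega_k$ with $c_k\ge0$ and $\sum c_k\le C|a|$. Then $|a|^2\le\langle a,b\rangle+C|a|\eta$.

Finally, a web or spin network $f$ is unchanged when each $\rho(\gamma_e)$ is replaced by $g_{e^-}^{-1}\rho(\gamma_e)g_{e^+}$. Hence, for every map $y$ from its vertices to $Y$,
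$$L_f(\rho)\le\sum_ed_{k(e)}\big(y_{e^-},\rho(\gamma_e)y_{e^+}\big)+C_f.\tag{3}$$
For webs, $k(e)=1$.

## 3. Three lemmas

### Finite networks

Let $Q$ be a $\Gamma$-graph with vertex set $Q_0$. Call a vector $\tau=(\tau_{e,k})$ of nonnegative numbers *feasible for $\rho$* if some $y:Q_0\to Y$ satisfies
$$d_k\big(y_{e^-},\rho(\gamma_e)y_{e^+}\big)\le\tau_{e,k}\quad\text{for all }e,k.$$
We write $\mathbf 1$ for the vector with all entries $1$.

**Lemma 1.** There are $f_1,\dots,f_N\in\mathcal F$, nonzero vectors $\mathbf m_1,\dots,\mathbf m_N$ of nonnegative integers, and a constant $C_Q$ such that, for all $\rho$ and $\tau$:

(a) if $\tau$ is feasible for $\rho$, then $L_{f_j}(\rho)\le\mathbf m_j\cdot\tau+C_Q$ for all $j$;

(b) if $L_{f_j}(\rho)\le\mathbf m_j\cdot\tau$ for all $j$, then $\tau+C_Q\mathbf 1$ is feasible for $\rho$.

*Proof.* Let $G^{Q_0}$ act on $\mathbb V=\bigoplus_{e,k}\mathrm{End}(V_k)$ by
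$$A_{e,k}\mapsto\pi_k(g_{e^-})A_{e,k}\pi_k(g_{e^+})^{-1}.$$
Put $A(\rho)=(\pi_k(\rho(\gamma_e)))_{e,k}$. We claim that the invariant ring has multihomogeneous generators $P_1,\dots,P_N$, of nonzero multidegrees $\mathbf m_j$, such that each $f_j(\rho)=P_j(A(\rho))$ belongs to $\mathcal F$.

By polarisation, an invariant of multidegree $(m_{e,k})$ comes from an invariant multilinear form. The space of these forms is the tensor product, over the vertices, of spaces of $G$-invariant tensors. So it is spanned by spin networks on the graph having $m_{e,k}$ copies of $e$ coloured $k$. By Hilbert's finiteness theorem, finitely many such invariants generate the ring.

For $SL_n$, regard $\wedge^k\mathbb C^n$ as a summand of $(\mathbb C^n)^{\otimes k}$. By the first fundamental theorem of invariant theory, the vertex tensors are spanned by products of pairings and alternating tensors. So the invariant ring is generated by connected contraction diagrams made of these tensors and the $A_{e,k}$. At $A(\rho)$, the tensor $A_{e,k}$ is $\rho(\gamma_e)^{\otimes k}$ composed with the antisymmetriser. The antisymmetriser is a nonzero multiple of two alternating tensors joined by $n-k\ge1$ strands. Each connected diagram thus becomes a nonzero multiple of a web. Rescaling and applying Hilbert's theorem proves the claim.

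Part (a) follows from the invariance and multihomogeneity of $P_j$, as in (3).

For (b) we use minimal vectors [KN]. Fix a norm on $\mathbb V$. Let $\mathcal N$ be the closed cone of vectors $B$ with $\|gB\|\ge\|B\|$ for all $g\in G^{Q_0}$. If $B\in\mathcal N$ is nonzero, its orbit closure misses $0$, so some $P_j(B)\ne0$. By homogeneity and compactness of the unit sphere, the set
$$\mathcal N_1=\{B\in\mathcal N:|P_j(B)|\le1\text{ for all }j\}$$
is bounded.

Put $A=(e^{-\tau_{e,k}}\pi_k(\rho(\gamma_e)))_{e,k}$. The hypothesis gives $|P_j(A)|\le1$. A vector of least norm in the orbit closure of $A$ therefore lies in $\mathcal N_1$. Hence some point of the orbit has all its components of operator norm at most $e^{C_Q}$, for a constant depending only on $Q$. This says that $\tau+C_Q\mathbf 1$ is feasible. ∎

### Difference quotients

**Lemma 2.** Every smooth curve $\sigma:[0,t]\to Y$ satisfies
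$$d_k(\sigma(0),\sigma(t))\le\int_0^t\omega_k(\dot\sigma^+)\,ds,\qquad\big|\vec d(\sigma(0),\sigma(t))-t\,\dot\sigma(0)^+\big|\le Ct\int_0^t|\nabla_s\dot\sigma|\,ds,$$
with $C$ independent of $\sigma$ and $t$.

*Proof.* Lift $\sigma$ to $g(s)\in G$ with $\xi=g^{-1}g'\in\mathfrak p$. Then $|\xi'|=|\nabla_s\dot\sigma|$. The operator $A(s)=d\pi_k(\xi(s))$ is Hermitian, with largest eigenvalue $\omega_k(\dot\sigma(s)^+)$. The operator $B(s)=\pi_k(g(0)^{-1}g(s))^*$ solves $B'=AB$, and $d_k(\sigma(0),\sigma(t))=\log\|B(t)\|_{\rm op}$. For $z(s)=B(s)z_0$,
$$(\log|z|)'=\langle Az,z\rangle/|z|^2.$$
This proves the first inequality.

Let $\mu$ be the largest eigenvalue of $A_0=A(0)$. Put $N=\dim V_k$, and take any $\eta>\sup_s\|A(s)-A_0\|_{\rm op}$. Choose $c\in[\mu-2N\eta,\mu)$ at distance at least $\eta$ from the spectrum of $A_0$. Let $z_0$ be a $\mu$-eigenvector, and put $q=\langle A_0z,z\rangle/|z|^2$. Then
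$$\tfrac12|z|^2q'=|(A_0-q)z|^2+\mathrm{Re}\langle(A_0-q)z,(A-A_0)z\rangle.$$
Whenever $q=c$, we have $|(A_0-q)z|\ge\eta|z|>|(A-A_0)z|$, so $q'>0$. Since $q(0)=\mu>c$, it follows that $q>c$ throughout. Thus $(\log|z|)'\ge c-\eta$, and
$$t\big(\mu-(2N+1)\eta\big)\le d_k(\sigma(0),\sigma(t))\le t(\mu+\eta).$$
The $\omega_k$ form a basis of $\mathfrak a^*$, so the second inequality follows. ∎

For an equivariant map $w:\widetilde M\to Y$ and $v\in T_x\widetilde M$, put
$$D_tw(v)=t^{-1}\,\vec d\big(w(x),w(\exp_xtv)\big).$$
This descends to $TM$. Let $\psi\in C_c^\infty(\mathbb R^m)$ be real and radial, with $\int|v|^2\psi^2\,dv=1$. Give $TM$ the measure
$$d\nu=\psi(v)^2\,dv\,dx/\mathrm{vol}(M).$$
On functions positively homogeneous of degree one, the $L^2(\nu)$ norm $\|\cdot\|_\nu$ equals $\|\cdot\|$.

Apply Lemma 2 to the images of geodesics under $u_\rho$. Minkowski's inequality, invariance of Liouville measure under the geodesic flow, and (1) give
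$$\|D_tu_\rho-\lambda_\rho\|_\nu\le C_\psi\,t\,R(\rho).\tag{4}$$

### Smoothing

The next lemma is a form of the centre-of-mass smoothing of Korevaar and Schoen [KS]. We need its constant to be close to $1$.

**Lemma 3.** For each $\varepsilon>0$ there are $\psi$ and $t_0>0$ such that
$$R(\rho)\le(1+\varepsilon)\|D_tw\|_\nu$$
for all $t<t_0$, all $\rho$, and all locally bounded $\rho$-equivariant Borel maps $w$.

*Proof.* Put $\phi(x,z)=\psi(t^{-1}\exp_x^{-1}z)$, extended by zero. This is smooth for small $t$. Let $\bar w(x)$ minimise
$$p\mapsto\tfrac12\int\phi(x,z)^2\,d(p,w(z))^2\,dz.$$
Since $Y$ has nonpositive curvature, the Hessian $H$ of this function is at least $\int\phi^2\,dz$. By the implicit function theorem, $\bar w$ is smooth. It is also equivariant. Put $Z(z)=\exp_{\bar w(x)}^{-1}w(z)$. Differentiating the critical point equation along an orthonormal basis $e_j$ at $x$ gives
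$$H\,d\bar w(e_j)=2\int(\partial_j\phi)\,\phi\,Z\,dz.$$

Write $z=\exp_xtv$. Then $dz=t^m(1+O(t^2))\,dv$ and, since $\psi$ is radial, $\partial_j\phi=-t^{-1}\partial_j\psi(v)$. The functions $\partial_j\psi$ are orthogonal in $L^2(\mathbb R^m)$, with squared norm $\|\nabla\psi\|_2^2/m$. Bessel's inequality gives
$$|d\bar w|^2(x)\le(1+O(t^2))\,\frac{4\|\nabla\psi\|_2^2}{m\|\psi\|_2^4}\;t^{-2}\int\psi^2|Z|^2\,dv.$$
By minimality, $\int\phi^2|Z|^2\,dz\le\int\phi^2\,d(w(x),w(z))^2\,dz$. Average over $M$ and use (H1):
$$R(\rho)^2\le\frac1{m\,\mathrm{vol}(M)}\int_M|d\bar w|^2\le(1+O(t^2))\,\frac{4\|\nabla\psi\|_2^2}{m^2\|\psi\|_2^4}\,\|D_tw\|_\nu^2.$$
The error depends only on $M$ and $\psi$.

If $\psi^2$ is $1/m$ times the standard Gaussian density, then $\|\psi\|_2^2=1/m$ and $\|\nabla\psi\|_2^2=1/4$, so the fraction equals $1$. A sufficiently wide cutoff of this function, renormalised, proves the lemma. ∎

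## 4. Proof of Theorem A

### Discretisation

Fix $\varepsilon$ and $\psi$ as in Lemma 3. Take $t<t_0$ so small that $t|v|+2t^2\le1$ on the support of $\psi$. Choose $x_1,\dots,x_J\in\widetilde M$ lifting a $t^2$-dense set of $J$ points of $M$. Choose an equivariant Borel map $x\mapsto[x]\in\bigcup_j\Gamma x_j$ with $d(x,[x])\le t^2$.

Let $Q_t$ have vertices $1,\dots,J$, with an edge from $j$ to $j'$ labelled $\gamma$ whenever $d(x_j,\gamma x_{j'})\le1$. A representation $\rho$ and points $y_j\in Y$ define an equivariant *step map*
$$w(x)=\rho(\gamma)y_j\quad\text{when }[x]=\gamma x_j.$$
If $v\in T_x\widetilde M$ lies over $\operatorname{supp}\nu$, the pair $([x],[\exp_xtv])$ determines an edge $e$ of $Q_t$, and
$$t\,D_tw(v)=\vec d\big(y_{e^-},\rho(\gamma_e)y_{e^+}\big).$$

**Proposition 4.** There is a finite nonempty set $\mathcal F_0\subset\mathcal F$ such that, with $r=\max_{f\in\mathcal F_0}L_f$,
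$$L_f\le C_f(1+R)\ \text{ for each }f\in\mathcal F,\qquad1+R\le Cr.\tag{5}$$

*Proof.* The first bound follows from (1) and (3), by sending every vertex to one point $u_\rho(x)$.

For the second, fix $\varepsilon$, $\psi$ and $t$. Let $\mathcal F_0$ contain the functions given by Lemma 1 for $Q_t$. By part (b), the vector $(r(\rho)+C)\mathbf 1$ is feasible for $\rho$. The corresponding step map has $|D_tw|\le C(r(\rho)+1)$ on $\operatorname{supp}\nu$. Now apply Lemma 3, and note that $r\ge\log2$. ∎

### The comparison

**Proposition 5.** Suppose $r_i,r_i'\to\infty$, $L(\rho_i)/r_i\to\ell$, and $L(\rho_i')/r_i'\to\ell'\le\ell$. Put $\mu_i=\lambda_{\rho_i}/r_i$ and $\mu_i'=\lambda_{\rho_i'}/r_i'$. Then
$$\limsup_{i\to\infty}\big(\|\mu_i-\mu_i'\|^2-\|\mu_i\|^2+\|\mu_i'\|^2\big)\le0.$$

*Proof.* By (5), $\mu_i$ and $\mu_i'$ are bounded. Let $u_i,u_i'$ be the harmonic maps, and fix $\varepsilon,\psi,t$ as above. Below, $C$ is independent of $t$ and $i$. The term $o(1)$ tends to zero as $i\to\infty$ with $t$ fixed, uniformly on $\operatorname{supp}\nu$.

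On $Q_t$, the vector $\tau^i$ with entries
$$\tau^i_{e,k}=d_k\big(u_i(x_{e^-}),u_i(\gamma_ex_{e^+})\big)$$
is feasible for $\rho_i$. Lemma 1 involves only finitely many functions $f_j$. So part (a) and $\ell'\le\ell$ give positive numbers $\delta_i\to0$ such that
$$L_{f_j}(\rho_i')/r_i'\le\mathbf m_j\cdot\tau^i/r_i+\delta_i\le\mathbf m_j\cdot(\tau^i/r_i+\delta_i\mathbf 1)\quad\text{for all }j.$$
By part (b), the vector $r_i'(\tau^i/r_i+\delta_i\mathbf 1)+C_{Q_t}\mathbf 1$ is feasible for $\rho_i'$. Let $w_i$ be the resulting $\rho_i'$-equivariant step map. Since $u_i$ is $Cr_i$-Lipschitz and $d(x,[x])\le t^2$, on $\operatorname{supp}\nu$ we have
$$\omega_k(D_tw_i)/r_i'\le\omega_k(D_tu_i)/r_i+Ct+o(1).$$

Fix $s\in(0,1)$. Let $w_i^s(x)$ be the point at fraction $s$ of the geodesic from $u_i'(x)$ to $w_i(x)$. This map is $\rho_i'$-equivariant, and convexity of $d_k$ gives
$$\omega_k\Big(\frac{D_tw_i^s}{r_i'}\Big)\le\omega_k\Big((1-s)\frac{D_tu_i'}{r_i'}+s\frac{D_tu_i}{r_i}\Big)+Ct+o(1).$$
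Apply Lemma 3 to $w_i^s$, followed by (2) and (4):
$$\|\mu_i'\|\le(1+\varepsilon)\big(\|(1-s)\mu_i'+s\mu_i\|+Ct+o(1)\big).$$
Let $i\to\infty$, then $t\to0$, then $\varepsilon\to0$. We obtain
$$\liminf_i\big(\|(1-s)\mu_i'+s\mu_i\|^2-\|\mu_i'\|^2\big)\ge0.$$
The expression in parentheses equals
$$s\big(\|\mu_i\|^2-\|\mu_i'\|^2\big)-s(1-s)\|\mu_i-\mu_i'\|^2.$$
Divide by $s$ and let $s\to0$. ∎

### Conclusion

If $\ell=\ell'$, apply Proposition 5 in both directions and add. This gives $\|\mu_i-\mu_i'\|\to0$. Applied to any two subsequences of one sequence, it shows that $\mu_i$ is Cauchy. Applied to two different sequences, it shows that the limit depends only on $\ell$. By (5), $\ell(f)\le C_f\|\Lambda_\ell\|$. This proves part (1) for semisimple $G$, and part (3) is now Proposition 5.

Now let $G$ be reductive. Then $Y$ is the product of the symmetric space of $G^{\rm ad}$ and a Euclidean space, and $\lambda_\rho$ splits accordingly. Its Euclidean component is a vector-valued harmonic one-form whose periods are given by the numbers $\log|\chi(\rho(\gamma))|$. By Hodge theory, it is a fixed linear function of finitely many of them. Since
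$$\log(2+|z|)=\max(\log|z|,0)+O(1),$$
and $\mathcal F$ contains both $\chi(\rho(\gamma))$ and its inverse, (5) and part (1) hold for $G$.

It remains to prove part (2). By (5), $R$ is locally bounded. Hence (H3) shows that $\rho\mapsto\lambda_\rho$ is continuous and that $R$ is proper. The function $r$ is comparable to $1+R$, so it is proper too.

By (5), the vectors $L/r$ lie in a product of compact intervals and have maximum $1$ on $\mathcal F_0$. The set of all such vectors is compact and embeds in the projective space. Therefore $\overline{\mathcal X}$ is compact and metrisable. Moreover, a sequence $\rho_i$ converges to a boundary point exactly when $r(\rho_i)\to\infty$ and $L(\rho_i)/r(\rho_i)$ converges to the normalised representative $\ell$ of that point. In that case, part (1) gives
$$\frac{\lambda_{\rho_i}}{1+R(\rho_i)}\longrightarrow\frac{\Lambda_\ell}{\|\Lambda_\ell\|}.$$
A map from a dense subset of a metric space to a metric space extends continuously if it has a limit at every point. This proves Theorem A. ∎

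## 5. Proof of Theorem B

Write $\zeta^*$ for the conjugate of $\zeta\in\mathfrak g=\mathfrak p\otimes\mathbb C$ with respect to $\mathfrak p$. Then $du(v)=\theta(v)+\theta(v)^*$.

**Lemma 6.** Suppose $r_i\to\infty$ and $\lambda_{\rho_i}/r_i\to\Lambda$ in $L^2$. Then $r_i^{-1}\cdot h(\rho_i)$ converges to a point $a=(a_j)\in\mathcal A$ depending only on $\Lambda$. Conversely, for almost every $v$,
$$\Lambda(v)=(\zeta+\zeta^*)^+,\tag{6}$$
where $\zeta\in\mathfrak a\otimes\mathbb C$ is any element with $I_j(\zeta)=a_j(v)$ for all $j$.

*Proof.* Invariance of $I_j$ gives $I_j(\lambda_\rho(e^{i\alpha}v))=I_j(e^{i\alpha}\theta(v)+e^{-i\alpha}\theta(v)^*)$. Therefore
$$I_j(\theta(v))=\frac1{2\pi}\int_0^{2\pi}e^{-in_j\alpha}\,I_j\big(\lambda_\rho(e^{i\alpha}v)\big)\,d\alpha.$$
The functions $\lambda_{\rho_i}/r_i$ are uniformly bounded on $SM$ by (1). So $r_i^{-1}\cdot h(\rho_i)$ converges in $L^2$, and hence in the finite-dimensional space $\mathcal A$. Its limit is determined by $\Lambda$.

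By (1), $[\theta_i,\theta_i^*]/r_i^2\to0$ in $L^2$. Pass to a subsequence along which this convergence, and that of $\lambda_{\rho_i}/r_i$, hold almost everywhere. At such a vector $v$, represent $\theta_i(v)/r_i$ by a bounded sequence in $\mathfrak g$, defined up to $K$. Any limit point $\zeta$ commutes with $\zeta^*$, so it is $K$-conjugate into $\mathfrak a\otimes\mathbb C$. It satisfies $I_j(\zeta)=a_j(v)$ and (6). By Chevalley's theorem, the values $I_j(\zeta)$ determine an element of $\mathfrak a\otimes\mathbb C$ up to the Weyl group, and this ambiguity does not affect (6). ∎

By (6), $\Lambda\ne0$ implies $a\ne0$. So if $\rho_i$ converges to a boundary point, Theorem A and Lemma 6 show that $h(\rho_i)$ converges to a point of $S(\mathcal A)$ depending only on that boundary point. The integral formula also shows that $h$ is continuous on $\mathcal X$. Hence $h$ extends continuously.

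On a Riemann surface of genus at least two, $h$ is onto, by the Hitchin section [Hi] and, for the centre, Hodge theory. The image of the extension is compact and contains $\mathcal A$, so it is $\overline{\mathcal A}$. ∎

## 6. Proof of Theorem C

Let $c$ be an essential separating simple closed curve, so that $\Gamma=\Gamma_1*_{\langle c\rangle}\Gamma_2$. Choose a Fuchsian representation $j:\Gamma\to SL_2(\mathbb R)$ with $j(c)$ diagonal. Put $\rho_0=\mathrm{Sym}^{n-1}\circ j$, written in an orthonormal weight basis $e_1,\dots,e_n$.

For a real traceless diagonal matrix $a$ with $a_1>\dots>a_n$, define
$$\rho_t^a=\rho_0\ \text{ on }\Gamma_1,\qquad\rho_t^a=e^{ta}\rho_0e^{-ta}\ \text{ on }\Gamma_2.$$
These are Goldman's generalised twist deformations [Go], and they lie in the Hitchin component. Related tree-like degenerations appear in [P2, Ma].

Each web function of $\rho_t^a$ is a finite linear combination of real exponentials in $t$. So $L(\rho_t^a)/t$ converges as $t\to\infty$. By Theorem A, $\lambda_{\rho_t^a}/t$ has a limit $\Lambda^a$.

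**Step 1: traces and lengths.** Put $\iota a=(-a_n,\dots,-a_1)$. If $\gamma$ is conjugate into a factor, the conjugacy class of $\rho_t^a(\gamma)$ is constant. Otherwise $\gamma$ is conjugate to $\alpha_1\beta_1\cdots\alpha_p\beta_p$, with $\alpha_i\in\Gamma_1\setminus\langle c\rangle$ and $\beta_i\in\Gamma_2\setminus\langle c\rangle$. Here $2p$ is the intersection number $i(\gamma,c)$.

Let $v_+$ and $v_-$ be the highest and lowest weight vectors of $\wedge^k\mathbb C^n$, and let $\Pi_\pm$ be the orthogonal projections onto their lines. Then
$$e^{-tp\,\omega_k(a+\iota a)}\wedge^k\rho_t^a(\alpha_1\beta_1\cdots\alpha_p\beta_p)\longrightarrow\prod_{i=1}^p\big(\wedge^k\rho_0(\alpha_i)\big)\Pi_+\big(\wedge^k\rho_0(\beta_i)\big)\Pi_-.$$
The vectors $v_\pm$ are the extreme vectors of an irreducible $SL_2$-summand of highest weight $k(n-k)$. So the trace of the limit is a nonzero multiple of
$$\prod_i\big(j(\alpha_i)_{21}\,j(\beta_i)_{12}\big)^{k(n-k)}.$$
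This is nonzero, because only powers of $c$ fix an endpoint of the axis of $c$.

Hence $\log(2+|\operatorname{tr}\wedge^k\rho_t^a(\gamma)|)$ and the logarithm of the spectral radius of $\wedge^k\rho_t^a(\gamma)$ are both
$$\tfrac t2\,i(\gamma,c)\,\omega_k(a+\iota a)+O(1).\tag{7}$$
These spectral radii determine the Weyl chamber valued length. So the limits in the two compactifications of Theorem C depend only on $a+\iota a$. Also, (7) and (1) show that $\Lambda^a\neq0$.

Now put
$$a^0=(n-1,n-3,\dots,1-n),\qquad b=\big(1,-\tfrac2{n-2},\dots,-\tfrac2{n-2},1\big),\qquad a=a^0+sb,$$
with $s>0$ small. Since $\iota b=-b$, the paths $\rho_t^a$ and $\rho_t^{a^0}$ have the same limits in both compactifications. By Lemma 6, their Hitchin images converge in $S(\mathcal A)$. We suppose that the two limits agree, and derive a contradiction.

**Step 2: the Fuchsian path.** Let $\varphi$ be the Jenkins–Strebel differential whose vertical foliation consists of one cylinder, with core $c$ and transverse measure $1$. Since $c$ separates, the transverse coordinate extends to a Lipschitz function $y:M\to[0,1]$, with $|dy|=|\mathrm{Re}\sqrt\varphi|$. The graphs $y^{-1}(0)$ and $y^{-1}(1)$ are spines of the two sides of $c$.

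We have $\rho_t^{a^0}=\mathrm{Sym}^{n-1}\circ j_t$ for a Fuchsian twist path $j_t$. Its harmonic maps factor through a totally geodesic hyperbolic plane whose tangent vectors have type proportional to $a^0$. By (7), $j_t$ converges to $[c]$ in Thurston's boundary. Wolf's theorem [W] then says that the Hopf differentials converge projectively to $\varphi$. By (6), $\Lambda^{a^0}$ is a positive multiple of $|\mathrm{Re}\sqrt\varphi|\,a^0$.

Our supposition and (6) now give
$$\Lambda^a=\kappa\,|\mathrm{Re}\sqrt\varphi|\,a^0\quad\text{for some }\kappa>0.\tag{8}$$

**Step 3: $\kappa|a^0|\le|a|$.** Fix a small $\eta>0$. Let $U$ be the lift of the annulus $\{\eta\le y\le1-\eta\}$ stabilised by $c$. Let $U_1,U_2$ be the adjacent lifts of the complementary subsurfaces, stabilised by $\Gamma_1,\Gamma_2$, with $y<\eta$ on $U_1$.

The element $\rho_0(c)$ preserves the flat $\exp(\mathfrak a)K$, and $Y$ is contractible. So there is a smooth $\rho_0$-equivariant map $w_0$ sending $U$ into this flat. Define
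$$w_t=w_0\ \text{ on }U_1,\qquad w_t=\exp\Big(t\,\frac{y-\eta}{1-2\eta}\,a\Big)w_0\ \text{ on }U,\qquad w_t=e^{ta}w_0\ \text{ on }U_2.$$
This extends to a $\rho_t^a$-equivariant Lipschitz map. For almost all unit vectors $v$,
$$|dw_t(v)|\le\frac{t|a|}{1-2\eta}\,|dy(v)|+C_\eta.$$
By (H1), letting $t\to\infty$ and then $\eta\to0$, we get $\|\Lambda^a\|\le|a|\,\|dy\|$. Together with (8), this gives $\kappa|a^0|\le|a|$.

**Step 4: $a_1\le\kappa a^0_1$.** Let $u_t$ be the harmonic map for $\rho_t^a$. We claim that every piecewise smooth path $\sigma$ from $x$ to $x'$ in $\widetilde M$ satisfies
$$\limsup_{t\to\infty}\tfrac1t\,d_1(u_t(x),u_t(x'))\le\kappa a_1^0\int_\sigma|\mathrm{Re}\sqrt\varphi|.\tag{9}$$
Suppose first that $\sigma$ is a geodesic segment. Apply the first inequality of Lemma 2 to all segments of the same length with initial vector within $\delta$ of that of $\sigma$, and average. By (1), moving the endpoints costs $O(\delta t)$. The averaged integral, divided by $t$, converges because $\lambda_{\rho_t^a}/t\to\Lambda^a$ in $L^2$. The right side of (8) is continuous, so letting $\delta\to0$ gives (9). The general case follows from the triangle inequality and approximation by broken geodesics.

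Choose $\alpha_1,\dots,\alpha_n\in\Gamma_1$ so that the lines $j(\alpha_i)[1:0]$ are distinct. Choose $\beta_1,\dots,\beta_n\in\Gamma_2$ so that the lines $j(\beta_i)^T[1:0]$ are distinct. Let $W$ be the web with two vertices and $n$ edges, labelled $\alpha_i\beta_i$.

Multiplying all its edge matrices on the right by $e^{ta}$ does not change $W$. Also, $e^{-ta_1}e^{ta}\to e_1e_1^T$. Therefore
$$e^{-nta_1}W(\rho_t^a)\longrightarrow\pm\det\big(\rho_0(\alpha_i)e_1\big)_i\,\det\big(\rho_0(\beta_i)^Te_1\big)_i.$$
The limit is nonzero, since $n$ distinct points of a rational normal curve in $\mathbb P^{n-1}$ are independent. So $L_W(\rho_t^a)/t\to na_1$.

Take $x$ in the lift of the first spine stabilised by $\Gamma_1$, and $x'$ in the lift of the second spine stabilised by $\Gamma_2$. We can join $x$ to $\alpha_i\beta_ix'$ by following the first spine, crossing one strip, and following a lift of the second spine. This path has transverse measure $1$. Apply (3) to $W$ at the points $u_t(x)$ and $u_t(x')$, and use (9). We get $na_1\le n\kappa a_1^0$.

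**Conclusion.** Since $b\perp a^0$, Steps 3 and 4 give
$$1+\frac s{n-1}\le\kappa\le\Big(1+s^2\frac{|b|^2}{|a^0|^2}\Big)^{1/2}.$$
This is false for small $s>0$. ∎

## 7. Proof of Theorem D

Let $P=p_1+\dots+p_k$ be the divisor of marked points. The variety $\mathcal M_B$ is smooth, connected and affine (see [Su, §1]). Its dimension is $2q$, where
$$q=n^2(g-1)+1+kn(n-1)/2\ge1.$$
Tame nonabelian Hodge theory [Si, Ko] identifies it homeomorphically with a moduli space $\mathcal M_{\rm Dol}$ of stable strongly parabolic Higgs bundles with full flags. The Hitchin map
$$h_P:\mathcal M_{\rm Dol}\to\mathcal A_P=\bigoplus_{j=1}^nH^0\big(\Sigma,K_\Sigma^j((j-1)P)\big)\cong\mathbb C^q$$
is proper [Y]. Outside a compact set it induces a map $\chi$ to $S(\mathcal A_P)$. We identify $S(\mathcal A_P)$ with the unit sphere in $\mathbb R^{2q}$.

Let $(Z,D=\bigcup D_i)$ be a simple normal crossings compactification of $\mathcal M_B$ whose dual complex $\Delta$ is simplicial. Choose neighbourhoods of the $D_i$ with nerve $\Delta$. Choose smooth functions $\phi_i\ge0$ on $Z\setminus D_i$, supported in these neighbourhoods, with $\phi_i=-\log|z_i|+O(1)$ for local equations $z_i$ of $D_i$. We require the error term to vanish in chosen coordinates near each zero-dimensional stratum. Near infinity, the evaluation map to $\Delta$ is
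$$\mathrm{ev}=\Big(\phi_i\Big/\sum_j\phi_j\Big)_i.$$

The geometric P=W conjecture asserts that $\chi\simeq\beta\circ\mathrm{ev}$ near infinity, for a homotopy equivalence $\beta:\Delta\to S(\mathcal A_P)$. This assertion is independent of the compactification [HS, Lemma 2.1]. We use Su's theorem [Su] that $\Delta\simeq S^{2q-1}$ whenever the classes are generic and one of them is regular.

**Step 1: construction of $\beta$.** Let $N$ be a large common multiple of the orders of the classes. Our representations factor through the fundamental group of the hyperbolic orbifold with cone order $N$ at each $p_i$. A torsion-free normal subgroup of finite index gives a closed Riemann surface $\Sigma'\to\Sigma$. Restriction is a morphism
$$\mathcal M_B\to\mathcal X=\mathrm{Hom}(\pi_1\Sigma',GL_n(\mathbb C))/\!/GL_n(\mathbb C).$$
The tame harmonic metric is the orbifold harmonic metric. So restriction intertwines the Hitchin maps, through the injective graded pullback $\mathcal A_P\to\mathcal A$. Since $h_P$ is proper, restriction is proper.

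By Theorem B, $\chi$ extends continuously to the compact set of limit points of $\mathcal M_B$ in the boundary of $\overline{\mathcal X}$. From here we follow the rank two argument of [HS, Proposition 3.3].

The functions $L_f/r$ separate boundary points. By Stone–Weierstrass, there are a finite set $\mathcal F_1\supset\mathcal F_0$ and a polynomial map $\Pi$ such that, near infinity,
$$\big|\Pi\big((L_f/r)_{f\in\mathcal F_1}\big)-\chi\big|<\tfrac14.$$
Choose $Z$ so that every $f\in\mathcal F_1$ extends to a morphism $Z\to\mathbb P^1$. Let $m_{fi}\ge0$ be its pole order along $D_i$. Then
$$L_f=\sum_im_{fi}\phi_i+O(1).$$
Since $r$ is proper, each $D_i$ is a pole of some $f\in\mathcal F_0$. So
$$b_f(w)=\frac{\sum_im_{fi}w_i}{\max_{f'\in\mathcal F_0}\sum_im_{f'i}w_i}$$
is continuous on $\Delta$, and $L_f/r-b_f\circ\mathrm{ev}\to0$ at infinity. With $b=(b_f)_{f\in\mathcal F_1}$, we get $|\Pi\circ b\circ\mathrm{ev}-\chi|<\frac12$ near infinity.

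Every $w\in\Delta$ is a limit of $\mathrm{ev}$ along a path $z_i=e^{-tw_i}$ approaching the corresponding stratum. Hence $|\Pi\circ b|\ge\frac12$ on $\Delta$. Put $\beta=\Pi\circ b/|\Pi\circ b|$. Normalised linear interpolation gives $\chi\simeq\beta\circ\mathrm{ev}$.

It remains to show that $\deg\beta=\pm1$.

**Step 2: the class of a Hitchin fibre.** For a neighbourhood $U$ of infinity, let
$$\partial:H^{2q-1}(U;\mathbb Z)\to H_c^{2q}(\mathcal M_B;\mathbb Z)\cong H_{2q}(\mathcal M_B;\mathbb Z)$$
be the coboundary followed by Poincaré duality. Let $\xi$ generate $H^{2q-1}(S(\mathcal A_P);\mathbb Z)$. Naturality for the proper map $h_P$ gives $\partial\chi^*\xi=\pm[F]$, where $F$ is a regular fibre.

Similarly, $(\phi_i)_i$ is a proper map from $\mathcal M_B$ to the cone on $\Delta$. Let $\sigma$ be a $(2q-1)$-simplex, with dual cochain $\sigma^*$. A point far out on the central ray of the cone on $\sigma$ is a regular value. Its fibre is a torus
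$$T_\sigma=\{|z_1|=\dots=|z_{2q}|=\epsilon\}.$$
So $\partial\,\mathrm{ev}^*[\sigma^*]=\pm[T_\sigma]$.

A generator of $H^{2q-1}(\Delta;\mathbb Z)\cong\mathbb Z$ is an integer combination of the classes $[\sigma^*]$. By Step 1,
$$[F]=\deg\beta\cdot\sum_\sigma c_\sigma[T_\sigma],\qquad c_\sigma\in\mathbb Z.$$
For any integral class $\alpha$ of degree two on a real $2q$-torus, $\int\alpha^q$ is $q!$ times an integer Pfaffian. Therefore
$$\int_F\alpha^q\in q!\,(\deg\beta)\,\mathbb Z\quad\text{for every }\alpha\in H^2(\mathcal M_B;\mathbb Z).\tag{10}$$

**Step 3: a theta class.** By the degree hypothesis, $K_\Sigma^n((n-1)P)$ is base point free. A general section of it, viewed as a section of $K_\Sigma(P)^n$, has only simple zeros. It therefore defines a smooth connected cyclic spectral curve. Hence a general point of $\mathcal A_P$ is a regular value of $h_P$ with a smooth connected spectral curve $S$. The genus of $S$ is $q$.

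The curve $S$ has a single point $\tilde p_i$ over each $p_i$. The residue of the Higgs field there is regular nilpotent, so it determines the flag. The spectral correspondence [BNR] thus identifies $F$ with a component of $\mathrm{Pic}(S)$.

For a parabolic Higgs bundle $E$, let $E_1$ be the one-dimensional quotient of the fibre at $p_1$ given by the flag. Let $e$ be the Euler characteristic of $E$. Scalars act trivially on the line
$$\det R\Gamma(\Sigma,E)\otimes E_1^{-e},$$
so these lines form a line bundle on $\mathcal M_{\rm Dol}$. Let $\alpha$ be its first Chern class.

Over $F$, we may take $E$ to be the direct image of a Poincaré bundle trivialised at $\tilde p_1$. Then $E_1$ is trivial, and $\alpha|_F$ is minus the theta class [ACGH, Chapters VII–VIII]. Poincaré's formula gives $\int_F\alpha^q=\pm q!$.

By (10), $\deg\beta=\pm1$. Since $\Delta$ is a homotopy sphere, $\beta$ is a homotopy equivalence. ∎
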